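\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\geq{\geqslant}
\def\leq{\leqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Growth of Sobolev norms]{Sharp growth of Sobolev norms for the periodic Schr\"odinger map flow on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q55; Secondary: 35B40, 32Q15}
\keywords{Schr\"odinger map flow; K\"ahler manifolds; Growth of Sobolev norms; Holonomy.}

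\begin{abstract}
Wang and Zhou completed the proof of Ding's conjecture that Schr\"odinger maps from the circle into compact K\"ahler manifolds exist for all time. We show that these maps can blow up at infinite time, and we find the optimal growth exponent. For every compact K\"ahler target, every smooth solution satisfies $\|u(t)\|_{H^s}\lesssim(1+|t|)^{s-1+\eps}$ for all $s\geq1$ and $\eps>0$. Conversely, on every compact K\"ahler manifold of complex dimension at least seven, each K\"ahler class contains a $C^0$-dense set of metrics admitting a smooth solution with $\|u(t)\|_{H^s}\asymp(1+t)^{s-1}$ for all $t\geq0$ and $s\geq1$. From dimension four on, this rate is attained along a sequence of times, and every slower concave rate occurs as well.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,\omega,J,h)$ be a complete K\"ahler manifold of complex dimension $n$ with bounded geometry, and let $\Sp=\R/2\pi\Z$. The Schr\"odinger map flow
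\begin{equation}\label{flow}
\left\{
\begin{aligned}
&\partial_tu=J\nabla_x\partial_xu,\qquad u:\R\times\Sp\to N,\\
&u(0)=u_0,
\end{aligned}\right.
\end{equation}
is the Hamiltonian flow of the energy
\[
\mathcal E(u)=\frac12\int_{\Sp}|\partial_xu|_h^2\,dx .
\]
We take the sign used by Ding \cite{Ding}. The opposite convention is obtained by replacing $J$ with $-J$.

Local solutions were constructed by Ding-Wang \cite{DW}, and Ding \cite{Ding} conjectured that they are global for compact targets. Rodnianski-Rubinstein-Staffilani \cite{RRS} proved this for Riemann surfaces, and also for general targets when the circle is replaced by the line. The remaining case is due to Wang-Zhou.

\begin{theorem}[Global well-posedness \cite{WZ}]
Every $u_0\in C^\infty(\Sp,N)$ generates a unique solution $u\in C^\infty(\R\times\Sp,N)$ of \eqref{flow}.
\end{theorem}

This leaves open the behavior as $t\to\infty$. The following question is the version for \eqref{flow} of a problem of Bourgain \cite{B00}.

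\subsection{Problem}
Can the higher Sobolev norms of a smooth periodic Schr\"odinger map into a compact K\"ahler manifold be unbounded? If so, how fast can they grow?

\medskip
For Hermitian locally symmetric targets, a conservation law keeps the $H^2$ norm bounded; see Koiso \cite{Koiso} and Pang-Wang-Wang \cite{PWW}. For a general target, the div-curl argument of \cite{WZ} shows that this norm grows by at most a fixed factor on time intervals of fixed length, which gives an exponential bound. We know of no earlier polynomial bound for general targets, and of no earlier unbounded orbit.

We answer both questions. When $N$ is compact, $\|u\|_{H^s}$ is computed through a fixed embedding of $N$ in a Euclidean space. Our first result is the upper bound.

\begin{theorem}\label{upper}
Suppose $N$ is a complete K\"ahler manifold with bounded geometry, $k\geq1$ is an integer and $\eps>0$. Every smooth solution of \eqref{flow} satisfies
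\begin{equation}\label{up1}
\|\nabla_x^k\partial_xu(t)\|_{L^2}\leq C\left(\|\nabla_x^k\partial_xu_0\|_{L^2}+(1+|t|)^{k+\eps}\right),
\end{equation}
where $C$ depends only on $N,k,\eps$ and $\mathcal E(u_0)$. If $N$ is compact, then for every real $s\geq1$,
\begin{equation}\label{up2}
\|u(t)\|_{H^s}\leq C(u_0,s,\eps)(1+|t|)^{s-1+\eps}.
\end{equation}
\end{theorem}

Our main result is that the exponent $s-1$ is attained.

\begin{theorem}\label{lower}
Suppose $(N,\omega_0,J)$ is any compact K\"ahler manifold of complex dimension $n\geq4$. Let $O\subset N$ be a nonempty open set and let $\delta>0$. There are a smooth K\"ahler form $\omega\in[\omega_0]$, with $\omega=\omega_0$ outside $O$ and $\|\omega-\omega_0\|_{C^0}<\delta$, and a closed geodesic $\gamma_0$ of $\omega$, such that the following holds for every $C^\infty$ neighborhood $\mathcal U$ of $\gamma_0$.
\begin{enumerate}[\rm(i)]
\item For every nondecreasing concave $\psi:[0,\infty)\to[1,\infty)$, there is a smooth solution of \eqref{flow} with $u_0\in\mathcal U$ and
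\[
\sup_{0\leq t'\leq t}\|u(t')\|_{H^s}\asymp\psi(t)^{s-1}\qquad\text{for all }t\geq0,\ s\geq1.
\]
In particular, one may take $\psi(t)=1+t$.
\item If $n\geq7$, there is a smooth solution of \eqref{flow} with $u_0\in\mathcal U$ and
\[
\|u(t)\|_{H^s}\asymp(1+t)^{s-1}\qquad\text{for all }t\geq0,\ s\geq1.
\]
\end{enumerate}
The implicit constants depend on $u$ and $s$, but not on $t$.
\end{theorem}

\begin{remark}
Theorem \ref{lower} applies, for instance, to $\C P^n$. The metric is explicit and real analytic near the closure of the trajectories. In case (ii), the bounds for $s=1,2,3$ show that a fixed positive part of the energy lies at frequencies comparable to $t$ for all large $t$. Hence no sequence $u(t_j)$ with $t_j\to\infty$ converges in $H^1$.
\end{remark}

\begin{remark}
We do not know whether unbounded orbits exist for compact targets with $n\leq3$. The loss $\eps$ in Theorem \ref{upper} can be removed for Riemann surfaces (Remark \ref{surface}), but we have not removed it in general.
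\end{remark}

Both proofs turn on the holonomy of the loop $u(t)$. For $n\geq2$ the holonomies at different times need not commute, so they cannot be removed by the moving change of variables of \cite{RRS}. We prove instead that the periodic $L^4$ and $L^6$ Strichartz estimates hold uniformly for arbitrary time-dependent matrix holonomy. Combined with modified energies, this gives Theorem \ref{upper}.

For Theorem \ref{lower}, we let a circle sweep out an isotropic torus whose normal bundle contains line bundles $\mathcal L$ and $\mathcal L^{-1}$ of degrees $\pm1$. Each sweep shifts the frequency of a normal oscillation by one unit, so the frequency grows linearly in time. Conservation of energy eventually reverses the motion. When the frequency passes through zero, a coupling between $\mathcal L$ and $\mathcal L^{-1}$ changes the amplitude of the oscillation. If the phase is right, the amplitude drops by a fixed factor, and the next excursion reaches a proportionally higher frequency. We show that one initial datum produces the right phase at every passage.

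There is a large literature on the corresponding problem for other equations. Polynomial upper bounds go back to Bourgain \cite{B96} and Staffilani \cite{St}. Our use of modified energies follows the approach of \cite{So,PTV,BPTV}, and the frames are those of \cite{CSU,RRS}. For the cubic Schr\"odinger equation, large finite growth on $\mathbb T^2$ was proved in \cite{CKSTT,GK}, and unbounded orbits on $\R\times\mathbb T^d$ in \cite{HPTV}. For infinite cascades on $\mathbb T^2$ see the recent preprint \cite{Chen}, and for the cubic Szeg\H{o} equation see \cite{GG}. Our solutions are exact and do not come from a resonant approximation. The ordinary differential equation behind them resembles a time reversal of the moduli trapping mechanism of Kofman et al.\ \cite{Kof}. The selection of phases is a horseshoe argument of the kind used for oscillatory motions in the Sitnikov problem \cite{Moser}.

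\subsection{Outline of the article}
Section \ref{NP} fixes notation. In Section \ref{bal} we derive a balance law at each order, and in Section \ref{str} we prove the Strichartz estimates. Section \ref{ub} contains the proof of Theorem \ref{upper}. In Section \ref{red} we construct the metric and a finite-dimensional invariant subsystem, whose orbits are studied in Section \ref{ode}. Theorem \ref{lower} is proved in Section \ref{lb}.

\section{Notations and Preliminaries}\label{NP}

We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. Up to the end of Section \ref{ub}, constants may depend on $N,k,\eps$ and the energy. Our curvature conventions are
\[
R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]},\qquad R(X,Y,Z,W)=\langle R(X,Y)Z,W\rangle .
\]
We regard $u^*TN$ as a Hermitian bundle, write $i$ for $J$, and put
\[
q=q_0=\partial_xu,\qquad q_j=\nabla_x^jq.
\]
Then $\partial_tu=iq_1$ and $[\nabla_t,\nabla_x]=R(iq_1,q)$, so
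\begin{equation}\label{qj}
\nabla_tq_j=iq_{j+2}+\sum_{l=0}^{j-1}\nabla_x^{j-1-l}\big(R(iq_1,q)q_l\big).
\end{equation}
The case $j=0$ shows that $\|q\|_{L^2}$ is conserved.

A \emph{monomial} is a scalar or vector expression $\Theta(u)(q_{j_1},\dots,q_{j_d})$, where the tensor $\Theta$ is formed by products and contractions from $h$, $J$, $R$ and the covariant derivatives of $R$. Such a tensor is bounded. The monomial has \emph{degree} $d$ and \emph{weight} $r=\sum(j_l+1)$, so it contains $r-d$ derivatives. The symbol $\cP_d^r$ stands for a finite linear combination of monomials of weight $r$ and degree at least $d$. Thus $\nabla_x\cP_d^r=\cP_d^{r+1}$, and the sum in \eqref{qj} is $\cP_3^{j+3}$.

\begin{lemma}\label{ibp}
In a scalar integral $\int_{\Sp}\cP_d^r$, one may assume that every monomial satisfies $\max j_l\leq\lceil\frac12\sum j_l\rceil$.
\end{lemma}

\begin{proof}
If a monomial violates this condition, its largest index exceeds all the others by at least two. Integrate by parts once in that factor. When the derivative falls on another factor, the largest index decreases. When it falls on $\Theta$, the degree increases and $\sum j_l$ decreases. The weight is unchanged, and the process terminates.
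\end{proof}

Fix $k\geq1$ and define the frequency scale
\[
\lambda(t)=\big(1+\|q_k(t)\|_{L^2}^2\big)^{1/2k}.
\]
Integration by parts gives $\|q_j\|_{L^2}^2\leq\|q_{j-1}\|_{L^2}\|q_{j+1}\|_{L^2}$. Also
\begin{equation}\label{agmon}
\|q_j\|_{L^\infty}^2\lesssim\|q_j\|_{L^2}^2+\|q_j\|_{L^2}\|q_{j+1}\|_{L^2}.
\end{equation}
Therefore
\begin{equation}\label{interp}
\|q_j(t)\|_{L^2}\lesssim\lambda(t)^j\quad(j\leq k),\qquad
\|q_j(t)\|_{L^\infty}\lesssim\lambda(t)^{j+1/2}\quad(j<k).
\end{equation}

\section{Higher order balance laws}\label{bal}

The K\"ahler symmetries allow us to remove all quartic terms from the derivative of $\|q_k\|_{L^2}^2$. For $k=1$ this is the identity used in \cite{WZ}.

\begin{lemma}\label{energy}
For every $k\geq1$, smooth solutions satisfy an identity of the form
\begin{equation}\label{mod}
\frac d{dt}\left(\|q_k\|_{L^2}^2+\int_{\Sp}\cP_4^{2k+2}\right)=\int_{\Sp}\cP_5^{2k+4}.
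\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbf R(X,Y,Z,W)=R(X^{1,0},Y^{0,1},Z^{1,0},W^{0,1})$. This form is complex linear and symmetric in $X,Z$, and antilinear and symmetric in $Y,W$. Moreover,
\begin{equation}\label{RR}
\begin{aligned}
R(X,Y,Z,W)={}&\mathbf R(X,Y,Z,W)-\mathbf R(Y,X,Z,W)\\
&-\mathbf R(X,Y,W,Z)+\mathbf R(Y,X,W,Z).
\end{aligned}
\end{equation}
Define a linear functional on polynomials in $\xi_1,\dots,\xi_4$ by
\[
\cQ(\xi^\alpha)=\int_{\Sp}\mathbf R(q_{\alpha_1},q_{\alpha_2},q_{\alpha_3},q_{\alpha_4}).
\]
It is invariant under $\xi_1\leftrightarrow\xi_3$ and under $\xi_2\leftrightarrow\xi_4$. Put $\Omega_j=\xi_1^{2j}-\xi_2^{2j}+\xi_3^{2j}-\xi_4^{2j}$, and let $\equiv$ denote equality modulo $\int\cP_5^{2k+4}$. For homogeneous $P$, integration by parts and \eqref{qj} give, respectively,
\begin{align}
\cQ\big((\xi_1+\xi_2+\xi_3+\xi_4)P\big)&\equiv0&&\text{if }\deg P=2k-1,\label{r1}\\
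\frac d{dt}\cQ(P)&\equiv i\cQ(\Omega_1P)&&\text{if }\deg P=2k-2.\label{r2}
\end{align}
Using \eqref{qj}, \eqref{RR}, \eqref{r1} and the symmetries of $\cQ$, in this order, we find
\begin{align*}
\frac d{dt}\|q_k\|_{L^2}^2
&=2\sum_{l=0}^{k-1}(-1)^{k-1-l}\int_{\Sp}R(iq_1,q,q_l,q_{2k-1-l})\\
&=2i(-1)^{k-1}\cQ\Big((\xi_1+\xi_2)\sum_{l=0}^{2k-1}(-\xi_3)^l\xi_4^{2k-1-l}\Big)\\
&\equiv2i(-1)^{k-1}\cQ(\xi_3^{2k}-\xi_4^{2k})=i(-1)^{k-1}\cQ(\Omega_k).
\end{align*}
On the hyperplane $\sum\xi_l=0$ we have $\Omega_1=2(\xi_1+\xi_2)(\xi_1+\xi_4)$, and $\Omega_k$ vanishes wherever either factor does. Hence $\Omega_k=\Omega_1P_k$ on this hyperplane, for a homogeneous polynomial $P_k$ of degree $2k-2$. By \eqref{r1} and \eqref{r2}, the correction $(-1)^k\Re\cQ(P_k)$ gives \eqref{mod}.
\end{proof}

\section{Strichartz type lemma with holonomy}\label{str}

Let $I=[t_0,t_0+\tau]$ with $\tau\leq T\leq1$. Let $b(t)$ be a continuous family of Hermitian $n\times n$ matrices with $\|b(t)\|\leq1$. We write $\Pi_L$ for the projection to spatial frequencies $|l|\leq L$. For $b=0$, the following estimates go back to Bourgain \cite{B93}.

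\begin{lemma}\label{strich}
Suppose that $\partial_tf-i(\partial_x+ib(t))^2f=F$ on $I\times\Sp$. Then for $L\geq1$ and $\eps>0$,
\begin{equation}\label{S}
\|f\|_{L^\infty_tL^2_x}+T^{-1/8}\|f\|_{L^4_{t,x}}+L^{-\eps}\|\Pi_Lf\|_{L^6_{t,x}}
\lesssim\|f(t_0)\|_{L^2}+T^{1/8}\|F\|_{L^{4/3}_{t,x}} .
\end{equation}
The constant depends only on $n$ and $\eps$.
\end{lemma}

We use the decoupling theorem of Bourgain-Demeter \cite{BD} in the following rescaled form. Partition an interval of length $L$ into intervals $\theta$ of length $L^{1/2}$. If $F_\theta$ has Fourier support in $\{(\sigma,\xi):\xi\in\theta,\ |\sigma+\xi^2|\leq L\}$, then
\begin{equation}\label{BD}
\Big\|\sum F_\theta\Big\|_{L^6(\R^2)}\leq C_\eps L^\eps\Big(\sum\|F_\theta\|_{L^6(\R^2)}^2\Big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{strich}]
Take $t_0=0$ and extend $b$ to $[0,1]$. The homogeneous propagator is the unitary operator
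\[
S(t)\sum_l c_le^{ilx}=\sum_le^{ilx-il^2t}W_l(t)c_l,\qquad \dot W_l=-i(2lb+b^2)W_l,\quad W_l(0)=1.
\]
The matrices $W_l$ are unitary, and
\begin{equation}\label{key}
\frac d{dt}(W_l^*W_{l'})=-2i(l'-l)W_l^*bW_{l'}.
\end{equation}
It suffices to prove
\begin{equation}\label{hom}
\|S(t)f\|_{L^4([0,T]\times\Sp)}\lesssim T^{1/8}\|f\|_{L^2},\qquad
\|S(t)\Pi_Lf\|_{L^6([0,1]\times\Sp)}\lesssim L^\eps\|f\|_{L^2}.
\end{equation}
Indeed, the dual of the first estimate is $\|\int_IS(s)^*F(s)\,ds\|_{L^2}\lesssim T^{1/8}\|F\|_{L^{4/3}}$. By the Christ-Kiselev lemma \cite{CK}, an integral operator bounded from $L_t^{p}$ to $L_t^{\tilde p}$ with $p<\tilde p$ remains bounded when its kernel is restricted to $s<t$. So Duhamel's formula gives \eqref{S}.

\emph{Step 1: the $L^4$ estimate.} Write
\[
|S(t)f|^2=\sum_me^{imx-im^2t}G_m(t),\qquad G_m(t)=\sum_le^{-2ilmt}g_{l,m}(t),
\]
where $g_{l,m}=c_l^*W_l^*W_{l+m}c_{l+m}$. By \eqref{key},
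\[
|g_{l,m}|\leq|c_l||c_{l+m}|,\qquad|\dot g_{l,m}|\leq2|m||c_l||c_{l+m}|.
\]
For $m\neq0$, the functions $e^{-2ilmt}$ are orthogonal on intervals of length $\pi/|m|$. On an interval $I'$ of at most this length, with left endpoint $t'$, write $g_{l,m}(t)=g_{l,m}(t')+\int_{I'}1_{s<t}\,\dot g_{l,m}(s)\,ds$. Minkowski's inequality gives
\[
\|G_m\|_{L^2(I')}\lesssim|m|^{-1/2}\Big(\|g_{l,m}(t')\|_{\ell^2_l}+\int_{I'}\|\dot g_{l,m}(s)\|_{\ell_l^2}\,ds\Big).
\]
Covering $[0,T]$ by such intervals, we get
\[
\|G_m\|_{L^2(0,T)}^2\lesssim(T+|m|^{-1})\sum_l|c_l|^2|c_{l+m}|^2.
\]
Use this for $|m|>T^{-1/2}$, and use $|G_m|\leq\sum|c_l|^2$ for the other $m$. Summing in $m$ gives $\|Sf\|_{L^4}^4\lesssim T^{1/2}\|f\|_{L^2}^4$.

\emph{Step 2: a short-time estimate for the free flow.} Let $L=2^{2^j}$ with $j\geq1$, and let $f$ have frequencies in a block of $L$ consecutive integers. Split this block into blocks $K$ of length $L^{1/2}$, and write $f=\sum f_K$. We claim that
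\begin{equation}\label{short}
\|e^{it\partial_x^2}f\|_{L^6([-1/L,1/L]\times\Sp)}\lesssim L^{\eps-1/6}\Big(\sum_K\|f_K\|_{L^6(\Sp)}^2\Big)^{1/2}.
\end{equation}
This is a standard consequence of decoupling; compare \cite{Sch}. By Galilean invariance, assume the block is $\{0,\dots,L-1\}$. Choose a Schwartz function $\phi$ with $|\phi|\geq1$ on $[-2\pi,2\pi]$ and $\operatorname{supp}\hat\phi\subset[-\frac14,\frac14]$. Apply \eqref{BD} to the components of $\phi(x)\phi(Lt)e^{it\partial_x^2}f_K$. After another Galilean transformation, $e^{it\partial_x^2}$ acts on $f_K$ by the multiplier $\chi(L^{-1/2}\xi)e^{-it\xi^2}$, with a fixed bump function $\chi$. Its kernel has $L^1(\R)$ norm $O((1+L|t|)^2)$. So the $K$-th piece has $L^6(\R^2)$ norm $O(L^{-1/6}\|f_K\|_{L^6})$, which proves \eqref{short}.

\emph{Step 3: the $L^6$ estimate.} Keep $f$ as in Step 2 and fix $l$ in its frequency block. By \eqref{key},
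\[
(\partial_t-i\partial_x^2)\big(W_l^*Sf\big)=-2W_l^*b\,(\partial_x-il)Sf .
\]
The matrices are independent of $x$, and $|W_l^*Sf|=|Sf|$. Put
\[
G(t)=\Big(\sum_K\|S(t)f_K\|_{L^6_x}^2\Big)^{1/2}.
\]
Let $I'\subset[0,1]$ be a closed interval of length $1/L$. Apply Duhamel's formula from a point where $G|_{I'}$ is minimal. By \eqref{short} and Bernstein's inequality,
\[
\|Sf\|_{L^6(I'\times\Sp)}\lesssim L^{\eps-1/6}\Big(\min_{I'}G+L\int_{I'}G\Big)\lesssim L^\eps\|G\|_{L^6(I')}.
\]
Summing sixth powers over a partition of $[0,1]$ and using Minkowski's inequality, we obtain
\[
\|Sf\|_{L^6([0,1]\times\Sp)}\leq C_\eps L^\eps\Big(\sum_K\|Sf_K\|_{L^6([0,1]\times\Sp)}^2\Big)^{1/2}.
\]
Let $D(L)$ be the best $L^2\to L^6$ constant for blocks of length $L$. Then $D(L)\leq C_\eps L^\eps D(L^{1/2})$ and $D(2)\lesssim1$. Hence $D(L)\lesssim C_\eps^jL^{2\eps}\lesssim L^{3\eps}$. For every $L\geq2$, the interval $[L,L^2]$ contains a number $2^{2^j}$. Since $\eps$ is arbitrary, \eqref{hom} follows.
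\end{proof}

\section{Upper bound for the Schr\"odinger map flow}\label{ub}

We first choose a frame in which Lemma \ref{strich} applies.

\begin{lemma}\label{gauge}
There is $c=c(N)>0$ with the following property. If $\int_I\int_{\Sp}|q|^3\leq c$, then $u^*TN$ has a smooth unitary frame over $I\times\Sp$ in which
\[
\nabla_x=\partial_x+ib(t),\qquad\nabla_t=\partial_t+A,
\]
where $b$ is Hermitian, $\|b\|\leq1$, and $|A|\lesssim|q|^2+\|q(t)\|_{L^3}^3$.
\end{lemma}

\begin{proof}
The endomorphism $V=\frac12R(iq,q)$ is skew-Hermitian. Since $R(iq,q_1)=R(iq_1,q)$, the operator $D_t=\nabla_t+V$ satisfies
\[
[D_t,\nabla_x]=R(iq_1,q)-\nabla_xV=-\tfrac12(\nabla_qR)(iq,q)=O(|q|^3).
\]
Take a unitary frame $e$ on $I\times\R$ with $D_te=0$ at $x=0$ and $\nabla_xe=0$ everywhere. Integration in $x$ gives $|D_te|\lesssim\|q(t)\|_{L^3}^3$ for $0\leq x\leq2\pi$. We have $e(t,x+2\pi)=e(t,x)\mathcal H(t)$ for a unitary matrix $\mathcal H$. Applying $D_t$ at $x=0$ gives $|\dot{\mathcal H}|\lesssim\|q(t)\|_{L^3}^3$.

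Some point of the unit circle has distance at least $2/n$ from the spectrum of $\mathcal H(t_0)$. If $c$ is small, its distance from the spectrum of $\mathcal H(t)$ is at least $1/n$ throughout $I$. A branch of the logarithm cut at this point gives $\mathcal H=e^{-2\pi ib}$ with $\|b\|\leq1$. By the holomorphic functional calculus, $|\dot b|\lesssim|\dot{\mathcal H}|$. The frame $e(t,x)\exp(ixb(t))$ is periodic and has the stated properties.
\end{proof}

\begin{lemma}\label{local}
There is $T\in(0,1]$, depending only on $N$, $k$ and the energy, such that for every $t_0$ the following holds on $[t_0,t_0+T]\times\Sp$, with $\lambda=\lambda(t_0)$:
\begin{align}
\|q_j\|_{L^\infty_tL^2_x}+\|q_j\|_{L^4_{t,x}}&\lesssim\lambda^j&&(j\leq k),\label{l1}\\
\|q_j\|_{L^\infty_{t,x}}\lesssim\lambda^{j+1/2},\qquad\|q_j\|_{L^6_{t,x}}&\lesssim\lambda^{j+\eps}&&(j<k).\label{l2}
\end{align}
\end{lemma}

\begin{proof}
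For $0\leq\tau\leq T$, with norms taken over $I=[t_0,t_0+\tau]$, set
\[
y(\tau)=\max_{j\leq k}\lambda^{-j}\big(\|q_j\|_{L^\infty_tL^2_x}+T^{-1/8}\|q_j\|_{L^4_{t,x}}\big).
\]
This function is continuous, and $y(0)\lesssim1$ by \eqref{interp}. Suppose $y(\tau)\leq K$, where $K\geq1$. Since $\|q\|_{L^3_x}^3\leq\|q\|_{L^2_x}\|q\|_{L^4_x}^2$, we have $\int_I\int|q|^3\leq T^{3/4}K^3$. For small $T$, Lemma \ref{gauge} applies and gives $\|A\|_{L^2_{t,x}}\lesssim T^{1/4}K^3$. In that frame, \eqref{qj} reads
\[
\partial_tq_j-i(\partial_x+ib)^2q_j=F_j,\qquad F_j=-Aq_j+\cP_3^{j+3}.
\]
H\"older's inequality gives $\|Aq_j\|_{L^{4/3}}\lesssim T^{3/8}K^4\lambda^j$.

A monomial of degree $d$ in $\cP_3^{j+3}$ has $j+3-d$ derivatives. Its indices are at most $k$, and they are less than $k$ if $d\geq4$. Put three factors in $L^4$ and the rest in $L^\infty$, using \eqref{agmon}. Its $L^{4/3}$ norm is then
\[
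\lesssim T^{3/8}K^d\lambda^{j+3-d+(d-3)/2}\leq T^{3/8}K^{k+3}\lambda^j .
\]
Lemma \ref{strich} yields $y(\tau)\leq C_0+CT^{1/2}K^{k+3}$, where we may assume $C_0\geq\max(1,y(0))$. Take $K=2C_0$ and then $T$ small. By continuity $y(T)\leq K$, which proves \eqref{l1} and the $L^\infty$ bound.

Lemma \ref{strich} now also gives $\|\Pi_Lq_j\|_{L^6}\lesssim L^{\eps/2}\lambda^j$. For $j<k$ we have $\partial_xq_j=q_{j+1}-ibq_j$, so
\[
\|(1-\Pi_L)q_j\|_{L^\infty_x}\lesssim L^{-1/2}\|q_j\|_{H^1}\lesssim L^{-1/2}\lambda^{j+1}.
\]
The choice $L=\lambda^2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Integrate \eqref{mod} from $t_0$ to $t\in[t_0,t_0+T]$, with both sides arranged as in Lemma \ref{ibp}. There are three kinds of terms.

A monomial of degree $d\geq4$ in the correction has $2k+2-d\leq2k-2$ derivatives, so all its indices are less than $k$. With two factors in $L^2$ and the rest in $L^\infty$, its integral is
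\[
\lesssim\lambda^{2k+2-d+(d-2)/2}\leq\lambda^{2k-1}.
\]

A monomial of degree five on the right has $2k-1$ derivatives. Its indices are at most $k$, and at most one equals $k$. Put a factor of highest order in $L^4_{t,x}$ and the others in $L^6_{t,x}$. Since $\frac14+\frac46<1$, its space-time integral is $O(\lambda^{2k-1+4\eps})$.

A monomial of degree $d\geq6$ on the right has all indices less than $k$. With six factors in $L^6_{t,x}$ and the rest in $L^\infty$, it contributes
\[
\lesssim\lambda^{2k+4-d+6\eps+(d-6)/2}\leq\lambda^{2k-2+6\eps}.
\]

After renaming $\eps\in(0,1)$, we obtain $\lambda(t)^{2k}\leq\lambda(t_0)^{2k}(1+C\lambda(t_0)^{\eps-1})$. Consequently,
\[
\lambda(t)^{1-\eps}\leq\lambda(t_0)^{1-\eps}+C .
\]
Since $T$ does not depend on $t_0$, iteration gives $\lambda(t)\lesssim\lambda(0)+(1+t)^{1/(1-\eps)}$. This proves \eqref{up1} for $t\geq0$. Replacing $J$ by $-J$ covers $t\leq0$.

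If $N$ is compact and embedded, then $|\partial_x^{k+1}u|$ is bounded by a sum of products $|q_{j_1}|\cdots|q_{j_d}|$ of weight $k+1$. By \eqref{interp}, $\|u(t)\|_{H^{k+1}}\lesssim\lambda(t)^k$. Interpolation with the $H^1$ bound gives \eqref{up2}.
\end{proof}

\begin{remark}\label{surface}
If $n=1$, then $S(t)$ is the free propagator followed by a translation and a phase. Deng-Fan-Guo-Guo-Luo \cite{DFGGL} recently proved that $\|e^{it\partial_x^2}f\|_{L^p([0,1]\times\Sp)}\lesssim\|f\|_{L^2}$ for $2<p<6$. The proof of Lemma \ref{local} then gives $\|q_j\|_{L^5_{t,x}}\lesssim\lambda^j$ for $j\leq k$. The terms of degree five are thus $O(\lambda^{2k-1})$, and Theorem \ref{upper} holds with $\eps=0$.
\end{remark}

\section{A finite-dimensional reduction}\label{red}

In this section we realize, as an exact subsystem of \eqref{flow}, the equations
\begin{equation}\label{sys}
\dot a=p,\qquad\dot p=-|w|^2a,\qquad\dot w=-i(a^2w+\bar w),\qquad(a,p,w)\in\R^2\times\C .
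\end{equation}
Put $m=1$ if $4\leq n\leq6$, and $m=2$ if $n\geq7$.

\begin{lemma}\label{embed}
Let $N,\omega_0,O,\delta$ be as in Theorem \ref{lower}. There are a K\"ahler form $\omega\in[\omega_0]$, equal to $\omega_0$ outside $O$ and with $\|\omega-\omega_0\|_{C^0}<\delta$, and a number $r_0>0$, with the following property. Any $m$ solutions $(a_\nu,p_\nu,w_\nu)$ of \eqref{sys} on $[0,\infty)$ with $|p_\nu|,|w_\nu|\leq r_0$ determine a smooth solution $u$ of \eqref{flow} such that
\begin{equation}\label{norm}
\|u(t)\|_{H^s}\asymp_s1+\sum_{\nu=1}^m|w_\nu(t)|(1+|a_\nu(t)|)^s\qquad(s\geq1).
\end{equation}
The zero solutions determine a closed geodesic $\gamma_0$, and $u_0\to\gamma_0$ in $C^\infty$ as the initial values of $(a_\nu,p_\nu,w_\nu)$ tend to zero.
\end{lemma}

No bound on $a_\nu$ is required, although $N$ is compact.

\begin{proof}
\emph{Step 1: the model.} On $\widetilde Y=(\C/2\pi\Z)\times\C^{3m}\times\C^{n-1-3m}$ use the coordinates
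\[
z=\theta+iy,\qquad(\zeta_\nu=a_\nu+ip_\nu,\ w_\nu^+,\ w_\nu^-)_{1\leq\nu\leq m},\qquad Z'.
\]
Define
\begin{equation}\label{Phi}
\begin{aligned}
\Phi=2y^2+|Z'|^2+\sum_\nu\Big(&2p_\nu^2+e^{2a_\nu y}|w_\nu^+|^2+e^{-2a_\nu y}|w_\nu^-|^2\\
&+2y^2\big(p_\nu^2+2\Re(w_\nu^+w_\nu^-)\big)\Big).
\end{aligned}
\end{equation}
This function is invariant under the $m$ commuting biholomorphisms
\begin{equation}\label{deck}
(\zeta_\nu,w_\nu^+,w_\nu^-)\mapsto(\zeta_\nu+1,e^{iz}w_\nu^+,e^{-iz}w_\nu^-),
\end{equation}
each of which fixes the other coordinates. They generate a free and proper action of $\Z^m$. Let $Y$ be the quotient, and let $\Sigma\subset Y$ be the compact torus $\{y=p_\nu=w_\nu^\pm=0,\ Z'=0\}$. If $d$ denotes the distance to $\Sigma$ in a fixed metric, then
\begin{equation}\label{jet}
\Phi=2y^2+|Z'|^2+\sum_\nu\big(2p_\nu^2+|w_\nu^+|^2+|w_\nu^-|^2\big)+O(d^3)
\end{equation}
for bounded $a_\nu$. Hence $\frac i2\partial\bar\partial\Phi$ is a K\"ahler form near $\Sigma$.

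\emph{Step 2: exact solutions.} We work on the open subset of $\widetilde Y$ where this form is positive. There $X=\partial_\theta$ is a holomorphic Killing field whose flow $\varphi_x$ is $2\pi$-periodic. Put
\[
H=\tfrac12|X|^2=\tfrac12\Phi_{z\bar z}=\tfrac18\Phi_{yy}.
\]
The Killing equation gives $\nabla_XX=-\operatorname{grad}H$. So $u(t,x)=\varphi_x(\gamma(t))$ solves \eqref{flow} if and only if
\begin{equation}\label{ham}
\dot\gamma=-J\operatorname{grad}H.
\end{equation}
The holomorphic involution
\[
(z,\zeta_\nu,w_\nu^+,w_\nu^-,Z')\mapsto(-z,\zeta_\nu,w_\nu^-,w_\nu^+,-Z')
\]
preserves $\Phi$ and sends $X$ to $-X$. It therefore preserves $H$. Thus $\operatorname{grad}H$ is tangent to the complex submanifold
\[
Y_0=\{z=0,\ Z'=0,\ w_\nu^+=w_\nu^-=:w_\nu/\sqrt2\},
\]
which is a component of the fixed point set. On $Y_0$ we have $\Phi=\sum(2p_\nu^2+|w_\nu|^2)$, so the induced metric is Euclidean in $(\zeta_\nu,w_\nu)$. Also,
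\[
H|_{Y_0}=\frac12+\frac12\sum_\nu\big(p_\nu^2+a_\nu^2|w_\nu|^2+\Re w_\nu^2\big).
\]
Hence \eqref{ham} restricts to $m$ uncoupled copies of \eqref{sys}.

The maps \eqref{deck} preserve $|w_\nu^\pm|$ when $y=0$. So if $|p_\nu|,|w_\nu|\leq r_0$ and $r_0$ is small, the projection of $u$ to $Y$ stays in a prescribed compact neighborhood of $\Sigma$, whatever the size of $a_\nu$.

\emph{Step 3: an embedding in $\C^n$.} For real $\theta,a$, let
\[
f(\theta,a)=\sum_{\ell\in\Z}e^{-i\ell\theta-10(a-\ell)^2},\qquad g(\theta,a)=f(\theta,a+\tfrac12).
\]
Both functions are multiplied by $e^{-i\theta}$ when $a$ increases by $1$. If $\operatorname{dist}(a,\Z)\leq\frac14$, one term of $f$ has modulus greater than $\frac12$, while the other moduli add up to less than $\frac1{100}$. So $f$ and $g$ have no common zero, and
\[
U=\frac1{\sqrt{|f|^2+|g|^2}}\begin{pmatrix}f&-\bar g\\g&\bar f\end{pmatrix}
\]
is a real analytic map into $SU(2)$. By quasi-periodicity and compactness, it extends holomorphically to a strip $|\Im z|,|\Im\zeta|<\delta_0$. The extension satisfies $\det U=1$ and
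\begin{equation}\label{U}
U(z,\zeta+1)=U(z,\zeta)\operatorname{diag}(e^{-iz},e^{iz}).
\end{equation}
Consequently
\[
\Psi=\Big(e^{iz},\ \Big(\frac{e^{2\pi i\zeta_\nu}}{2\pi},\ U(z,\zeta_\nu)\binom{w_\nu^+}{w_\nu^-}\Big)_{\nu},\ Z'\Big)
\]
is invariant under \eqref{deck}. It maps $\{|y|,|p_\nu|<\delta_0\}\subset Y$ biholomorphically onto an open subset of $\C^n$. Since $U$ is unitary when $y=p_\nu=0$, expanding the exponentials and using \eqref{jet} gives
\begin{equation}\label{G}
G:=\Phi-|\Psi|^2+(1-2y)+\sum_\nu\Big(\frac1{4\pi^2}-\frac{p_\nu}\pi\Big)=O(d^3).
\end{equation}
The functions $y$ and $p_\nu$ are pluriharmonic on $Y$. Thus $\partial\bar\partial\Phi=\partial\bar\partial(|\Psi|^2+G)$.

\emph{Step 4: gluing into $N$.} Suppose a real function $G$ vanishes to third order along a compact submanifold of a K\"ahler manifold. Let $d$ be the distance to this submanifold, and let $\chi$ be a cutoff equal to $1$ near $0$. Then
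\[
\big\|\partial\bar\partial\big(\chi(d^2/r^2)G\big)\big\|_{C^0}=O(r)\qquad\text{as }r\to0.
\]
So we may add $\frac i2\partial\bar\partial G$ to the K\"ahler form near the submanifold, by an exact change that is arbitrarily small in $C^0$ and supported arbitrarily close to it.

We do this twice. Near a point of $O$, the form $\omega_0$ has a potential $|Z|^2+O(|Z|^3)$ in suitable holomorphic coordinates. A first change makes it Euclidean on a small ball. Choose $c>0$ so that $c\Psi(\Sigma)$ lies in this ball, and identify a neighborhood of $\Sigma$ with its image under $c\Psi$. By \eqref{G}, a second change produces a form $\omega$ equal to $\frac i2c^2\partial\bar\partial\Phi$ near $\Sigma$. Multiplying a metric by a constant does not change \eqref{flow}. So for small $r_0$, the maps of Step 2 are solutions with target $(N,\omega)$.

\emph{Step 5: the norms.} In the coordinates $Z/c$, the nonzero components of $u(t,x)$ are $e^{ix}$, the constants $e^{2\pi i\zeta_\nu}/2\pi$, and, by \eqref{U},
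\[
\frac{w_\nu}{\sqrt2}\,U(x,\zeta_\nu-\ell_\nu)\binom{e^{-i\ell_\nu x}}{e^{i\ell_\nu x}},\qquad\ell_\nu=\lfloor a_\nu\rfloor .
\]
The point $\zeta_\nu-\ell_\nu$ stays in a compact set. So $U(\cdot,\zeta_\nu-\ell_\nu)$ and its inverse are uniformly bounded multipliers on $H^s$, which gives \eqref{norm} in these coordinates.

The composition estimate $\|F(u)\|_{H^s}\lesssim1+\|u\|_{H^s}$ holds for smooth $F$ and uniformly bounded $u$. Applied in both directions, it transfers \eqref{norm} to the fixed embedding of $N$; here $\|u(t)\|_{H^s}\gtrsim1$ because the energy is positive and conserved. Finally, the zero solutions give a stationary nonconstant loop, that is, a closed geodesic. The convergence of $u_0$ follows from the explicit formula.
\end{proof}

\section{Some orbits of the reduced system}\label{ode}

Along \eqref{sys} we have $\big|\frac d{dt}|w|^2\big|\leq2|w|^2$. So solutions are global, and $w$ never vanishes if $w(0)\neq0$. The system has the symmetry $(a,p,w)\mapsto(-a,-p,w)$. We work on a level set of its energy,
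\begin{equation}\label{level}
p^2+a^2|w|^2+\Re w^2=v^2,\qquad v>0.
\end{equation}
We first show that $|w|$ is almost constant while $|a|$ is large.

\begin{lemma}\label{adiab}
Suppose that $a$ is a real monotone $C^1$ function on an interval, with $|a|\geq M\geq2$. If $\dot w=-i(a^2w+\bar w)$ and $w\neq0$, then the oscillation of $\log|w|$ on this interval is $O(M^{-2})$.
\end{lemma}

\begin{proof}
We have $\frac d{dt}|w|^2=-2\Im w^2$ and $\frac d{dt}\Re w^2=2a^2\Im w^2$. Hence $\mathcal I=|w|^2+a^{-2}\Re w^2$ satisfies
\[
\dot{\mathcal I}=\Re w^2\,\frac d{dt}a^{-2},\qquad\Big|\frac d{dt}\log\mathcal I\Big|\leq\frac43\Big|\frac d{dt}a^{-2}\Big|.
\]
Since $a^{-2}$ is monotone and $\big|\mathcal I/|w|^2-1\big|\leq M^{-2}$, the claim follows.
\end{proof}

For small $w$, the passage through $a=0$ is governed by the linear equation
\begin{equation}\label{lin}
\dot W=-i(v^2t^2W+\overline W),\qquad W(0)=w_0.
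\end{equation}

\begin{lemma}\label{scat}
The limits $|w_0|_\pm=\lim_{t\to\pm\infty}|W(t)|$ exist and define Euclidean norms on $\C=\R^2$. For all $v>0$ outside a countable set, there is $\mu>1$ such that
\[
\min_{w\neq0}\frac{|w|_+}{|w|_-}=\mu^{-1},\qquad\max_{w\neq0}\frac{|w|_+}{|w|_-}=\mu .
\]
\end{lemma}

\begin{proof}
Put $s=v^{2/3}t$, $\kappa=v^{-2/3}$ and $V=e^{is^3/3}W$. Then $V'=\kappa B(s)V$, where $B(s)$ is the real matrix of the map $V\mapsto-ie^{2is^3/3}\overline V$. This matrix is symmetric and trace-free. We allow $\kappa\in\C$ in this matrix equation.

Integration by parts shows that $B_\pm(s)=\int_s^{\pm\infty}B=O(s^{-2})$ as $s\to\pm\infty$. Moreover,
\[
\big((1+\kappa B_\pm)V\big)'=\kappa^2B_\pm BV .
\]
By Gronwall's inequality, the fundamental matrix normalized at $s=0$ converges as $s\to\pm\infty$, locally uniformly in $\kappa$. Its limits $S_\pm(\kappa)$ are entire, have determinant one, and satisfy
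\[
S_\pm(\kappa)=1+\kappa\int_0^{\pm\infty}B+O(\kappa^2).
\]
For $\kappa>0$ we have $|w|_\pm=|S_\pm w|$. Now
\[
S_+^{T}S_+-S_-^{T}S_-=2\kappa\int_\R B+O(\kappa^2),\qquad\int_\R e^{2is^3/3}\,ds=2^{2/3}\pi\operatorname{Ai}(0)\neq0.
\]
So the entire function $S_+^TS_+-S_-^TS_-$ has only countably many zeros. For every other $\kappa>0$, the matrix $S_+S_-^{-1}\in SL(2,\R)$ is not orthogonal, and its singular values are $\mu^{\pm1}$ with $\mu>1$.
\end{proof}

Fix such a $v$. From now on constants may depend on $v$. For small $w_0\neq0$, consider the solution of \eqref{sys} with
\begin{equation}\label{data}
a(0)=0,\qquad p(0)=\sqrt{v^2-\Re w_0^2},\qquad w(0)=w_0.
\end{equation}

\begin{lemma}\label{exc}
For small $w_0\neq0$, the function $a$ has a first positive zero $\tau=\tau(w_0)$. The time $\tau$, the return value $\cT w_0=w(\tau)$, and the total change $\Delta(w_0)$ of $\arg w$ on $[0,\tau]$ depend continuously on $w_0$. As $\rho=|w_0|_+\to0$,
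\begin{gather}
|w(t)|\asymp\rho\ \text{ on }[0,\tau],\qquad|\cT w_0|_-/\rho\to1,\label{e1}\\
\rho\tau\to\pi,\qquad\sup_{0\leq t\leq\tau}|\rho a(t)-v\sin\rho t|\to0,\label{e2}\\
\rho^3\Delta(w_0)\to-\pi v^2/2.\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
Fix $M\geq2$. Below, $o(1)$ refers to $\rho\to0$ with $M$ fixed, uniformly in $\arg w_0$.

On bounded time intervals $|w|\lesssim\rho$, so $a=vt+o(1)$ in $C^1$. The equation for $w$ is linear once $a$ is given, so $w=W+o(\rho)$ there, with $W$ as in \eqref{lin}. Thus $a$ first reaches $M$ at a time $t_M=M/v+o(1)$. Applying Lemma \ref{adiab} to $W$, we get
\begin{equation}\label{amp}
|w(t)|=\rho\exp\big(O(M^{-2})+o(1)\big)
\end{equation}
at $t=t_M$.

The function $a$ is concave while it is positive. So it has at most two intervals of monotonicity before it returns to $M$, and Lemma \ref{adiab} extends \eqref{amp} to this whole period. Since $\ddot a=-|w|^2a$, Sturm comparison shows that the return occurs at a finite time $t_M'$. By \eqref{level}, $p(t_M')=-v+o(1)$.

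The bounded-time approximation now applies again. It shows that $a$ vanishes at $\tau=t_M'+M/v+o(1)$, with $p(\tau)=-v+o(1)$. It also shows that on $[t_M'-\tau,0]$, the function $w(\tau+\cdot)$ differs by $o(\rho)$ from the solution of \eqref{lin} with datum $w(\tau)$. Hence, by Lemma \ref{adiab},
\[
|w(t_M')|=|w(\tau)|_-\exp\big(O(M^{-2})+o(1)\big).
\]
Taking $M=2$ gives the first part of \eqref{e1}. Letting $\rho\to0$ and then $M\to\infty$ gives the second. The continuity statements hold because the zeros $0$ and $\tau$ of $a$ are simple.

The function $\alpha(s)=\rho a(s/\rho)$ solves
\[
\alpha''=-\rho^{-2}|w(s/\rho)|^2\alpha,\qquad\alpha(0)=0,\quad\alpha'(0)=v+o(1).
\]
The coefficient $\rho^{-2}|w|^2$ is bounded above and below by positive constants, so $\rho\tau$ is bounded by Sturm comparison. Since \eqref{amp} holds outside two $s$-intervals of length $O(\rho M)$, the coefficient tends to $1$ in $L^1(0,\rho\tau)$. Therefore $\alpha-v\sin s\to0$ in $C^1([0,\rho\tau])$. Any limit point $\sigma$ of $\rho\tau$ satisfies $\cos\sigma=-1$ and $\sin s\geq0$ on $[0,\sigma]$, so $\sigma=\pi$. This proves \eqref{e2}.

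Finally, $\frac d{dt}\arg w=-a^2+O(1)$. Thus $\rho^3\Delta=-\int_0^{\rho\tau}\alpha^2\,ds+O(\rho^2)$, which gives \eqref{e3}.
\end{proof}

By the symmetry of \eqref{sys}, negative excursions of $a$ are described by the same map $\cT$. So the values of $w$ at the successive zeros of $a$ are the iterates $\cT^jw_0$, as long as these remain small. Fix $\beta,\eta>1$ with
\begin{equation}\label{par}
\beta\eta^2\leq\mu,\qquad\eta^8<\beta.
\end{equation}

\begin{lemma}\label{shadow}
There is $\rho_*>0$ with the following property. For every sequence $\rho_j\in(0,\rho_*]$ with $\beta^{-1}\leq\rho_{j+1}/\rho_j\leq\beta$, there is $w_0$ such that
\[
\rho_j\leq|\cT^jw_0|_+\leq\eta\rho_j\qquad\text{for all }j\geq0.
\]
\end{lemma}

\begin{proof}
Call a continuous path $c$ in $\C\setminus\{0\}$, defined on a compact interval, a \emph{$\rho$-crossing} if the range of $|c|_+$ is $[\rho,\eta\rho]$ and a continuous argument of $c$ has oscillation at most $2\pi$. We claim that if $c$ is a $\rho_j$-crossing, then some restriction of $\cT c$ is a $\rho_{j+1}$-crossing.

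Take $\rho_*$ small. By \eqref{e1},
\begin{equation}\label{minus}
\eta^{-1}\rho_j\leq|\cT c|_-\leq\eta^2\rho_j .
\end{equation}
By \eqref{e3}, the oscillation of $\arg\cT c=\arg c+\Delta(c)$ is at least
\[
\frac{\pi v^2}4(1-\eta^{-3})\rho_j^{-3}-2\pi>4\pi .
\]
Its range therefore contains an interval, of length less than $2\pi$, whose endpoints are directions in which $|w|_+/|w|_-$ equals $\mu^{-1}$ and $\mu$. Restrict the path so that $\arg\cT c$ has exactly this range. By \eqref{minus} and \eqref{par}, $|\cT c|_+$ then takes a value at most $\mu^{-1}\eta^2\rho_j\leq\rho_{j+1}$, and a value at least $\mu\eta^{-1}\rho_j\geq\eta\rho_{j+1}$. One more restriction makes its range exactly $[\rho_{j+1},\eta\rho_{j+1}]$. This proves the claim.

Start with a radial $\rho_0$-crossing $c$. The claim gives nested nonempty compact intervals, on the $j$-th of which $\cT^jc$ is a $\rho_j$-crossing. Take $w_0$ to be the value of $c$ at a point of their intersection.
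\end{proof}

Let $0=t_0<t_1<\cdots$ be the zeros of $a$ for the solution \eqref{data} given by Lemma \ref{shadow}. After decreasing $\rho_*$, Lemma \ref{exc} gives, uniformly in $j$,
\begin{equation}\label{sum}
t_{j+1}-t_j\asymp\rho_j^{-1},\qquad\max_{[t_j,t_{j+1}]}|a|\asymp\rho_j^{-1},\qquad|w|\asymp\rho_j\ \text{ on }[t_j,t_{j+1}].
\end{equation}
In particular $t_j\to\infty$.

\section{Growing solutions of the Schr\"odinger map flow}\label{lb}

\begin{proof}[Proof of Theorem \ref{lower}]
Take $\omega$, $r_0$ and $\gamma_0$ from Lemma \ref{embed}. The solutions of Lemma \ref{shadow} satisfy $a(0)=0$, $|w|\lesssim_v\rho_*$ and $p^2\leq v^2+|w|^2$. Choose first a small $v$ allowed by Lemma \ref{scat}, and then a small $\rho_*$. Then Lemma \ref{embed} applies to all these solutions and produces maps with $u_0\in\mathcal U$.

(i) The function $\psi$ is Lipschitz on $[1,\infty)$. Choose $c>0$ so that $c\psi$ has Lipschitz constant at most $\beta-1$ there. Starting from $\sigma_0=0$, define
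\[
A_j=\rho_*^{-1}+c\big(\psi(1+\sigma_j)-\psi(1)\big),\qquad\sigma_{j+1}=\sigma_j+A_j .
\]
Then $A_j\leq A_{j+1}\leq\beta A_j$. Apply Lemma \ref{shadow} with $\rho_j=1/A_j$. If $m=2$, take the second solution of \eqref{sys} to be zero. By \eqref{norm} and \eqref{sum},
\[
\max_{t_j\leq t\leq t_{j+1}}\|u(t)\|_{H^s}\asymp A_j^{s-1}.
\]
Let $t\in[t_j,t_{j+1}]$ with $j\geq1$. Since $A_{j-1}\asymp A_j$, we obtain
\[
\sup_{0\leq t'\leq t}\|u(t')\|_{H^s}\asymp A_j^{s-1},\qquad t\asymp1+\sigma_j .
\]
Concavity gives $\psi(Ct)\leq C\psi(t)$ for $C\geq1$. Hence $A_j\asymp\psi(1+\sigma_j)\asymp\psi(t)$. On the compact interval $[0,t_1]$ the assertion is trivial.

(ii) Here $m=2$. We choose two solutions whose passages through $a=0$ are far apart. For $\nu=1,2$, apply Lemma \ref{shadow} with $\rho_j^\nu=\rho_*\beta^{-j-\nu/2}$, and let $t_j^\nu$ be the zeros of $a_\nu$. By \eqref{sum},
\begin{equation}\label{both}
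|w_\nu(t)|\asymp(1+t)^{-1},\qquad|a_\nu(t)|\lesssim1+t .
\end{equation}
By \eqref{e2}, as $j\to\infty$,
\[
\eta^{-1}-o(1)\leq\pi^{-1}\rho_j^\nu\,(t_{j+1}^\nu-t_j^\nu)\leq1+o(1).
\]
Put $K=\pi/(\rho_*(\beta-1))$. Summing the geometric series, we get
\[
\eta^{-2}K\beta^{j+\nu/2}\leq t_j^\nu\leq\eta^2K\beta^{j+\nu/2}\qquad\text{for all large }j.
\]
By \eqref{par}, the logarithms of any large zero of $a_1$ and any large zero of $a_2$ differ by at least $\frac12\log\beta-4\log\eta>0$. So there is $c>0$ such that, for every large $t$, at least one of $a_1,a_2$ has no zero within distance $ct$ of $t$.

For that index $\nu$, the excursion containing $t$ has length comparable to $t$, and $t$ lies at least a fixed fraction of this length from both ends. The sine profile in \eqref{e2} gives $|a_\nu(t)|\gtrsim t$. Together with \eqref{both} and \eqref{norm}, this yields
\[
\|u(t)\|_{H^s}\asymp(1+t)^{s-1}
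\]
for all large $t$, and hence for all $t\geq0$.
\end{proof}

\end{document}
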